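\documentclass[12pt]{article}

\usepackage{latexsym,amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}

\def\sphere{{\mathbb S}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\cA{{\cal A}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cN{{\cal N}}
\def\cP{{\cal P}}
\def\cQ{{\cal Q}}
\def\cR{{\cal R}}
\def\cS{{\cal S}}
\def\cW{{\cal W}}
\def\area{{\rm area}}
\def\id{{\rm id}}

\begin{document}

\title{The quantization of the symplectic groupoid and the classification of amenable Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove a counterpart for Poisson manifolds of the classification of injective factors. We consider ergodic amenable Poisson manifolds whose generic leaf is the standard $\R^{2n}$, up to measurable isomorphisms that are symplectomorphisms on the leaves. The geometric quantization of the symplectic groupoid gives an injective factor, whose flow of weights is the flow defined by the modular class. In rank two, quantization is a bijection onto the infinite dimensional injective factors. In every rank it becomes a bijection onto the properly infinite ones after taking the product with the standard Podle\'s sphere. This stabilization cannot be avoided: in rank four, ball packing obstructions distinguish a continuum of Poisson manifolds with the same type and the same flow.
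\end{abstract}

\section{Introduction}

A Poisson manifold is expected to be the classical limit of an operator algebra. The symplectic groupoid offers a way to construct this algebra: one prequantizes the groupoid \cite{WeXu}, chooses a multiplicative polarization \cite{Hawkins}, and multiplies polarized sections by convolution. Three questions then arise. Does the result depend on the polarization? Which algebras are obtained? How much of the Poisson manifold can be recovered from its algebra?

Bonechi, Ciccoli, Staffolani and Tarlini \cite{BCST} carried out the construction for the standard Podle\'s sphere; projective spaces were later treated in \cite{BCQT}. A singular real polarization gave them the groupoid of Sheu \cite{Sheu}. A complex polarization gave them a Hilbert algebra, and so a von Neumann algebra, in which the modular function becomes the modular operator. This supports the analogy between the modular class and Tomita--Takesaki theory proposed by Weinstein \cite{Weinstein}. For the sphere, however, the algebra is a factor of type I. The strength of modular theory appears beyond this case: by the work of Connes, Krieger and Haagerup, the type and the flow of weights are {\it complete} invariants of an injective factor.

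We show that the same is true on the classical side, and that quantization identifies the two classifications. A von Neumann algebra is a measure theoretic object, so we allow isomorphisms of Poisson manifolds that are only measurable in the transverse direction, while they are smooth and symplectic along the leaves. We consider ergodic amenable Poisson manifolds in which almost every leaf is the standard symplectic $\R^{2n}$. No group action or integrable system is assumed. For this class we obtain the following answers.

\begin{itemize}
\item[$i$)] Every complex polarization whose density of states is bounded above and below gives the same injective factor $\cW(M)$. Its flow of weights is the modular flow of $M$ (Theorem \ref{quantization}).
\item[$ii$)] In rank two, $M\mapsto\cW(M)$ is a bijection between isomorphism classes of Poisson manifolds and of infinite dimensional injective factors. Every class is represented by a smooth Poisson structure on $\sphere^2$, $\T^3$ or $\sphere^3$ (Theorem \ref{rank_two}). The factor is also the algebra of a groupoid of Bohr--Sommerfeld leaves (Proposition \ref{real}).
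\item[$iii$)] In any rank, $M\times\sphere^2$ and $M'\times\sphere^2$ are isomorphic if and only if $\cW(M)$ and $\cW(M')$ are stably isomorphic. Here $M$ and $M'$ have the same rank and $\sphere^2$ is the Podle\'s sphere (Theorem \ref{main}).
\item[$iv$)] In rank four there is a continuum of pairwise non isomorphic $M$ of type II$_1$, which all become isomorphic after multiplication by $\sphere^2$ (Theorem \ref{rigidity}).
\end{itemize}

The closest earlier results concern actions of $\R^d$, $d\geq2$. Rudolph \cite{Rudolph} proved that the free ergodic probability preserving ones are all smoothly orbit equivalent; for such actions of $\R^2$ our classification is essentially his theorem. Versions without control of volumes were obtained by Feldman \cite{Feldman} for nonsingular actions and by Slutsky \cite{Slutsky} for Borel actions. The topology of hyperfinite laminations is studied in \cite{BH}. From this literature we take the use of nested regions and of back and forth constructions.

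In higher rank these constructions run into symplectic rigidity, as ($iv$) shows. We replace them by an absorption principle, which requires no embedding of one region into another. It is modelled on Fell absorption and on the stabilization theorem of \cite{BGR}; for a stable equivalence theorem concerning single symplectic manifolds see \cite{EG}. Statement ($i$) is an application of Connes' random operators \cite{Connes79}, and the obstruction used in ($iv$) comes from \cite{ECH}.

Section 2 contains the definitions and the results of ergodic theory that we use. In Section 3 we introduce the modular flow and quantize the symplectic groupoid. In Section 4 we exhaust the leaves by compact sets. Section 5 treats rank two, Section 6 arbitrary rank, and Section 7 the examples of rank four.

\section{Notations and conventions}\label{conventions}

Manifolds are second countable and carry the Lebesgue measure class. Von Neumann algebras have separable predual. We write $\Pi$ for the Poisson tensor and $B_k\subset\R^{2n}$ for the closed ball of radius $k$. Volumes on a leaf are Liouville volumes.

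\subsection{Poisson manifolds as measure spaces}

A subset of $(M,\Pi)$ is {\it saturated} if it is a union of symplectic leaves. We call $M$ {\it ergodic} if every saturated Borel set is null or conull.

\begin{defn}
$M$ is a Darboux Poisson manifold of rank $2n>0$ if all the leaves in some conull saturated Borel set are symplectomorphic to the standard $\R^{2n}$.

A measurable isomorphism $M\cong M'$ is a Borel bijection between conull saturated Borel sets that preserves the measure class and maps each leaf symplectomorphically onto a leaf.
\end{defn}

In rank two the Darboux condition says that almost every leaf is a plane of infinite area \cite{GreeneShiohama}; the condition on the area is automatic if $M$ is compact and regular. Further examples are given by essentially free actions of $\R^{2n}$ and, by \cite{McDuff}, by leaves that are complete simply connected K\"ahler manifolds of nonpositive curvature. By $\sphere^2$ we always mean the Podle\'s sphere, with $\Pi=-i(1+|z|^2)\partial_z\wedge\partial_{\bar z}$. Its open leaf has infinite area, so $\sphere^2\cong\R^2$.

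From now on $M$ is ergodic and Darboux. The points of rank $2n$ form an open conull set, and we replace $M$ by it. We discard null saturated Borel sets without further mention.

\subsection{The space of leaves}

Take a locally finite countable cover of $M$ by foliation boxes, each a relatively compact sub-box of a larger one. Let $X_0$ be the set of plaques, {\it i.e.} the disjoint union of the transverse factors. Plaques are relatively compact in their leaves, and a compact subset of a leaf meets finitely many of them. Lying in the same leaf is a countable Borel equivalence relation $\cR$ on $X_0$, which preserves the Lebesgue class. We fix a probability measure in this class; the word ``probability'' refers to it. We call $M$ {\it amenable} if $\cR$ is amenable, or equivalently \cite{CFW} an increasing union of Borel relations $\cR_j$ with finite classes.

A {\it transversal} is a standard Borel space $X$ with a countable-to-one Borel map to $X_0$. Each $x\in X$ determines a leaf $L_x$, and this defines a relation $\cR_X$. A subset of $X$ is null if the union of its leaves is null.

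Removing from each plaque $x$ the earlier boxes, we get a Borel partition of $M$ into {\it cells} $C_x$. Suppose that $\cR$ has a $\sigma$-finite invariant measure $\nu$ in the Lebesgue class. It is unique up to a constant and induces an invariant measure $\nu$ on every transversal. It also defines a measure on $M$,
\begin{equation}\label{measure}
m(A)=\int {\rm vol}(A\cap C_x)\,d\nu(x)\;.
\end{equation}
By invariance of $\nu$, this formula holds for any Borel family of disjoint subsets of leaves that covers $A$ and is indexed by a transversal. We say that $M$ is of {\it type} I$_\infty$ if it has a conull leaf, and of type III if there is no $\nu$. In the remaining case it is of type II$_1$ or II$_\infty$, according to whether $m(M)$ is finite or infinite.

An {\it identification of the leaf spaces} of $M$ and $M'$ is a measure class preserving orbit equivalence between non null transversals. It gives a bijection $L\mapsto L'$ between leaves, and allows us to regard transversals of $M$ as transversals of $M'$. A measurable isomorphism induces such an identification, and by (\ref{measure}) it preserves the type. Conversely, given an identification, any Borel family of symplectomorphisms $L\to L'$ is a measurable isomorphism, by Fubini's theorem.

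The Jankov--von Neumann selection theorem \cite{Kechris} gives symplectomorphisms $\varphi_x:\R^{2n}\to L_x$, $x\in X_0$, depending on $x$ as a Borel map into $C^\infty(\R^{2n},M)$. (Surjectivity is a Borel condition: it amounts to the completeness of the pull back of a complete metric.) Read in these charts, compact sets, functions and embeddings of leaves become points of Polish spaces, and this defines Borel families of such objects. All the choices below are indexed by transversals and are subject to Borel conditions. By the same theorem we make them in a Borel way.

\subsection{Equivalence relations and injective factors}

The {\it associated flow} of $\cR$ is the translation of $t$ on the algebra of those functions in $L^\infty(X_0\times\R)$ that are invariant under
\begin{equation}\label{maharam}
(u,t)\mapsto(\gamma(u),\,t-\log|\det D\gamma(u)|)
\end{equation}
for all changes of transverse coordinates $\gamma$. It is preserved by identifications of leaf spaces, and it is the translation flow of $\R$ exactly when $\nu$ exists. We use the following classical results.

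\begin{itemize}
\item[(F1)] {\it Comparison} (see \cite{FM}). Let $X,Y$ be transversals, with $Y$ non null. If the type is III, or if $\nu(X)\leq\nu(Y)$, there is a Borel injection $X\to Y$ that preserves the leaves.

\item[(F2)] Ergodic amenable relations of type III with conjugate associated flows are orbit equivalent \cite{Krieger}. So are any two ergodic amenable relations that preserve nonatomic probability measures \cite{Dye}.

\item[(F3)] The algebra $W^*(\cR_X)$ of a non null transversal consists of the bounded measurable families, indexed by the leaves, of operators on $\ell^2(\{x\in X:L_x=L\})$. If $M$ is amenable it is an injective factor, whose flow of weights is the associated flow. It has type I exactly when there is a conull leaf. If $\nu$ exists, its trace is $T\mapsto\int\langle T\delta_x,\delta_x\rangle d\nu(x)$ \cite{FM,Connes79,CT}.

\item[(F4)] Infinite dimensional injective factors are classified by their type (I$_\infty$, II$_1$, II$_\infty$, III) and their flow of weights. Each of them is the algebra of the orbit relation of an ergodic nonsingular transformation \cite{Connes76,Krieger,Haagerup}.
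\end{itemize}

\section{Geometric quantization of the symplectic groupoid}

\subsection{The modular flow}

Let $V$ be a smooth positive density on $M$ and let $\chi_f$ be the hamiltonian vector field of $f$. The modular vector field is, up to the choice of sign, the derivation $f\mapsto{\rm div}_V\chi_f$. It lifts the hamiltonian vector fields to $M\times\R$:
$$
\tilde\chi_f=\chi_f-({\rm div}_V\chi_f)\,\partial_s\;.
$$
This is the Poisson counterpart of the crossed product by the modular group, in the spirit of \cite{Weinstein}.

\begin{defn}
The modular flow of $M$ is the translation of $s$ on the algebra of those functions in $L^\infty(M\times\R)$ that are invariant under the flows of all the $\tilde\chi_f$, $f\in C^\infty_c(M)$.
\end{defn}

\begin{lemma}\label{flow}
The modular flow is conjugate to the associated flow of $\cR$.
\end{lemma}
{\it Proof}. In a box with transverse coordinate $u$ write $V=e^h\,|\omega^n/n!|\,du$, where $\omega$ is the form on the leaves. Hamiltonian flows preserve $u$ and $\omega$, so ${\rm div}_V\chi_f=\chi_f(h)$. Hence the $\tilde\chi_f$ annihilate $u$ and $t=s+h$, and they span the directions along which $u$ and $t$ are constant. The invariant functions over the box are therefore the functions of $(u,t)$. In a second box, with $u'=\gamma(u)$, we have $h'=h-\log|\det D\gamma|$. The local functions thus agree on overlaps exactly when they are invariant under (\ref{maharam}). $\square$

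\medskip

For amenable $M$ we denote by $\cW(M)$ the injective factor that has the type of $M$ and the modular flow as its flow of weights. It exists and is unique by (F3) and (F4). We now show that it is the outcome of quantization.

\subsection{Complex polarizations}

Let $\cG(M)$ be the groupoid of cotangent paths modulo homotopy \cite{CF}. Over a leaf $L\simeq\R^{2n}$ it is an extension of the pair groupoid $L\times L$ by the conormal spaces of $L$. When $M$ is integrable, $\cG(M)|_L$ is coisotropic and its symplectic reduction is $L\times\bar L$. A polarization $F$ of the leaves then defines a multiplicative polarization of the groupoid, the inverse image of $F\times\bar F$, and the polarized sections descend to $L\times L$. We describe them directly there, which does not require integrability.

Fix $\hbar>0$. The leaf $L$ has a prequantum line bundle $\Lambda_L$, unique up to an isomorphism that is itself unique up to a constant phase. So the bundle $\Lambda_L\boxtimes\Lambda_L^*$ and the algebra $B(L^2(L,\Lambda_L))$ are canonical, and the chart $\varphi_x$ identifies the latter with a fixed algebra. Let $\cN$ be the algebra of bounded measurable families $T_L\in B(L^2(L,\Lambda_L))$, modulo null sets.

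A {\it complex polarization} is a Borel family of smooth complex structures on the leaves that make them K\"ahler. Let $\cH_L\subset L^2(L,\Lambda_L)$ be the space of holomorphic sections. Its orthogonal complement is spanned by the images under $\bar\partial^*$ of countably many test forms, so the projections onto the $\cH_L$ define $p\in\cN$. The {\it density of states} is $b=\sum_i|\sigma_i|^2$, for an orthonormal basis $\sigma_i$ of $\cH_L$. We call the polarization {\it regular} if $b$ lies between two positive constants. For flat leaves $b=(2\pi\hbar)^{-n}$.

The {\it quantization} of $M$ is $p\cN p$. Its elements are the polarized sections $\sigma(y,y')$ of $\Lambda_L\boxtimes\Lambda^*_L$ that define bounded operators, with
$$
\sigma_1*\sigma_2(y,y')=\int_L\sigma_1(y,z)\sigma_2(z,y')\,d{\rm vol}(z)\;,\qquad \sigma^*(y,y')=\overline{\sigma(y',y)}\;.
$$
Apart from half-forms, which we omit, this is the convolution considered in \cite{BCST}.

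\begin{thm}\label{quantization}
Let $M$ be amenable. For every $\hbar$ and every regular complex polarization, $p\cN p$ is isomorphic to $\cW(M)$.
\end{thm}
{\it Proof}. Let $X_1\subset X_0$ index the cells of positive volume. It meets each leaf in an infinite set. Let $\Lambda_x$ be the fibre of $\Lambda_{L_x}$ at $\varphi_x(0)$. Radial parallel transport in the charts gives
$$
L^2(L,\Lambda_L)=\bigoplus_{x\in X_1,\ L_x=L}L^2(C_x)\otimes\Lambda_x\;.
$$
By \cite{CFW}, $\cR_{X_1}$ is generated by one transformation $S$, which has no periodic points. Choose a unit vector in each of the canonical lines ${\rm Hom}(\Lambda_x,\Lambda_{Sx})$. Their compositions identify coherently all the $\Lambda_x$ of one leaf. Choosing also an orthonormal basis of each $L^2(C_x)$, we obtain
$$
\cN\simeq W^*(\cR_{X_1})\,\bar\otimes\,B(\ell^2)\;.
$$
By (F3) and Lemma \ref{flow}, the nonzero corner $p\cN p$ is an injective factor whose flow of weights is the modular flow. It has type I, II or III when $M$ does. If $\nu$ exists, the trace of $p$ is
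$$
\int_{X_1}{\rm Tr}(1_{C_x}\,p\,1_{C_x})\,d\nu(x)=\int_Mb\,dm\;,
$$
which is finite exactly when $M$ is of type II$_1$. We conclude by (F4). $\square$

\medskip

We shall see that regular polarizations exist on $M$ in rank two, and on $M\times\sphere^2$ in any rank.

\section{Exhaustion of the leaves}

A {\it packing} of $M$ is a Borel family, indexed by a transversal, of pairwise disjoint compact subsets of leaves, which is locally finite in each leaf.

\begin{lemma}\label{exhaustion}
Let $M$ be amenable. There are packings $\cP_1,\cP_2,\ldots$ by sets of volume at least $1$ such that, in almost every leaf:
\begin{itemize}
\item[$i$)] each compact set lies in the interior of a member of $\cP_k$ for all large $k$;
\item[$ii$)] if $P\in\cP_j$, $Q\in\cP_k$ and $j<k$, then $P\cap Q=\emptyset$ or $P\subset{\rm int}\,Q$.
\end{itemize}
In rank two the members can be taken to be smooth closed discs.
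\end{lemma}
{\it Proof}. Call a plaque $x$ {\it $j$-good} if every plaque whose closure meets the closure of $x$ is $\cR_j$-equivalent to $x$. Every plaque is $j$-good for large $j$. Consider the union of the closures of the $j$-good plaques. Each of its components involves a single class of $\cR_j$, and so is compact. The components form a packing $\cQ_j$. These packings satisfy ($i$), because a compact connected set is covered by finitely many plaques.

In rank two we modify $\cQ_j$ as follows. Fix a complete metric on $M$; the induced metrics on the leaves are complete. For $C\in\cQ_j$ let $\hat C$ be the union of $C$ and the relatively compact components of $L\setminus C$. Two such sets are disjoint or nested. Keep only those of diameter at most $r_j$. We take $r_j$ so large that, with probability at least $1-2^{-j}$, a plaque is not $j$-good or its component is kept. By the Borel--Cantelli lemma ($i$) still holds. The sets that are kept form a locally finite family, so each lies in a maximal one, and the maximal ones form a packing.

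A compact connected subset of the plane with connected complement has a basis of neighbourhoods made of smooth discs. We enlarge each maximal set to such a disc, by a distance smaller than $1$ and smaller than a third of its distance from the others. This gives the new $\cQ_j$.

To obtain ($ii$), in any rank, choose $j_1<j_2<\cdots$ inductively so that the following holds for $x\in X_0$ with probability at least $1-2^{-k}$. Some member of $\cQ_{j_k}$ contains in its interior both $\varphi_x(B_k)$ and those members of $\cQ_{j_1},\ldots,\cQ_{j_{k-1}}$ that contain $\varphi_x(0)$. Let $\cP_k$ consist of the members of $\cQ_{j_k}$ that have volume at least $1$ and lie in the interior of a member of $\cQ_{j_l}$ for every $l>k$. Then ($ii$) holds. For almost every $x$ and all large $k$, the member of $\cQ_{j_k}$ around $\varphi_x(B_k)$ exists and belongs to $\cP_k$, again by Borel--Cantelli. This proves ($i$). $\square$

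\medskip

A member $P$ of $\cP_k$ contains finitely many members of the earlier packings. We call the maximal ones the {\it children} of $P$. They are disjoint and lie in the interior of $P$.

\section{Poisson manifolds of rank two}

\subsection{Construction of isomorphisms}

Symplectic embeddings of closed discs are understood to extend to a neighbourhood. We need a standard consequence of Moser's method.

\begin{lemma}\label{discs}
Let $P$ be a finite disjoint union of closed symplectic discs and let $Q$ be a closed symplectic disc with $\area(P)<\area(Q)$. Let $D\subset{\rm int}\,P$ be a finite disjoint union of closed discs. Every symplectic embedding $g:D\to{\rm int}\,Q$ extends to a symplectic embedding $P\to{\rm int}\,Q$.
\end{lemma}
{\it Proof}. Moser's theorem gives some symplectic embedding $e:P\to{\rm int}\,Q$. By the disc theorem there is a compactly supported diffeomorphism $f$ of ${\rm int}\,Q$ with $fe=g$ near $D$. The form $f^*\omega-\omega$ has integral zero and compact support in the connected surface ${\rm int}\,Q\setminus e(D)$, so it has a compactly supported primitive there. Moser's isotopy then makes $f$ symplectic without changing it near $e(D)$, and $fe$ is the extension. $\square$

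\begin{prop}\label{back_forth}
Two amenable $M,M'$ of rank two with the same type and conjugate modular flows are measurably isomorphic.
\end{prop}
{\it Proof}. In type I$_\infty$ both are isomorphic to $\R^2$. In the other types we identify the leaf spaces by (F2). In type II$_1$ we apply Dye's theorem to transversals with $\nu(X)/m(M)=\nu'(X')/m'(M')<\infty$, so that $m(M)=m'(M')$ once $\nu$ and $\nu'$ are identified. Choose charts $\varphi'_x$ of $L'_x$ for $x\in X_0$, and packings $\cP_j$, $\cP'_j$ by discs as in Lemma \ref{exhaustion}.

A {\it partial isomorphism} $g$ is a packing of $M$ by closed discs, with a Borel family of symplectic embeddings of these discs into the corresponding leaves of $M'$, whose images form a packing. Its inverse is a partial isomorphism too. We claim that, given $g$ and $k$, there is a partial isomorphism $g'$ such that for $x\in X_0$, with probability at least $1-2^{-k}$:
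\begin{itemize}
\item[$a$)] $\varphi_x(B_k)$ lies in the interior of a disc of $g'$;
\item[$b$)] $g'$ extends $g$ on each disc of $g$ that meets $\varphi_x(B_k)$ or whose image meets $\varphi'_x(B_k)$.
\end{itemize}

Take $\cP=\cP_j$ with $j$ so large that, with probability greater than $1-2^{-k}$, some $P_x\in\cP$ contains in its interior $\varphi_x(B_k)$ and the finitely many discs in ($b$). In type II we can also assume
\begin{equation}\label{room}
m\Big(\bigcup\cP\Big)<m'(M')\;.
\end{equation}
In type II$_1$ this is automatic, because a packing misses a nonempty open subset of each leaf. In type II$_\infty$ we pass to a subfamily of finite measure, with an arbitrarily small loss of probability.

We now reserve room for the discs of $\cP$ in $M'$. Cut each cell $C$ of $M'$ into $\lfloor\area(C)/\delta\rfloor$ Borel pieces of area $\delta$ and a remainder. Let $Y_\delta$ be the transversal of these pieces. Let $X_\delta$ consist of $\lfloor\area(P)/\delta\rfloor+1$ copies of each $P\in\cP$. In type II, Fatou's lemma and the bound $\area(P)\geq1$ give
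$$
\lim_{\delta\to0}\delta\,\nu(Y_\delta)=m'(M')\;,\qquad \delta\,\nu(X_\delta)\leq(1+\delta)\,m\Big(\bigcup\cP\Big)\;.
$$
By (\ref{room}) and (F1), $X_\delta$ injects into $Y_\delta$ for small $\delta$. In type III the same follows from (F1) alone. In both cases we get pairwise disjoint, relatively compact Borel sets $W_P\subset L'$ with $\area(W_P)>\area(P)$.

Assign $P\in\cP$ to $Q\in\cP'_l$ if the interior of $Q$ contains $W_P$ and the images of all the discs of $g$ that lie in ${\rm int}\,P$. Every $P$ is assigned to a unique $Q$ when $l$ is large. The discs assigned to a given $Q$ are finite in number, and their total area is smaller than $\area(Q)$. By Lemma \ref{discs} they embed disjointly in ${\rm int}\,Q$, by maps that extend $g$ on the discs in their interiors. These embeddings form a partial isomorphism $g'$. It satisfies ($a$) and ($b$) whenever $P_x$ is assigned, and the claim follows by taking $l$ large.

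Starting from the empty $g_0$, obtain $g_k$ by applying the claim to $g_{k-1}$ for odd $k$, and to its inverse for even $k$. For almost every $x$ the conclusions hold for all large $k$. By ($b$), the discs $D_k$ of $g_k$ around $\varphi_x(0)$ eventually increase, and the maps $g_k|_{D_k}$ extend one another. By ($a$) for odd $k$ the interiors of the $D_k$ cover $L_x$. By ($a$) for even $k$ their images cover $L'_x$. Hence $\lim g_k$ is a Borel family of symplectomorphisms $L\to L'$. $\square$

\subsection{Compact models}

Realizing a prescribed flow by a diffeomorphism of a compact manifold is a delicate matter, see \cite{Katznelson,JHawkins}. Our task is easier, because a Poisson tensor is allowed to vanish.

\begin{prop}\label{models}
Let $N$ be a closed connected $3$-manifold. Every injective factor of type {\rm II}$_\infty$ or {\rm III} is $\cW(N,\Pi)$ for a smooth ergodic amenable Darboux Poisson structure $\Pi$ on $N$.
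\end{prop}
{\it Proof}. We first find open conull sets $J,J'\subset(0,1)$ and an orientation preserving diffeomorphism $S:J\to J'$ that is ergodic, aperiodic, and has the required associated flow. In type II$_\infty$ we take an irrational rotation.

In type III we use (F4) and the theorem of Dooley and Hamachi \cite{DH}: every ergodic nonsingular transformation is orbit equivalent to the adic map of an ordered Bratteli diagram with a Markov measure. Represent the cylinder sets by nested intervals, subdividing each interval in the proportions given by the transition probabilities at its terminal vertex. The measure has no atoms, so this identifies the path space with $(0,1)$. The adic map sends countably many cylinders onto cylinders with the same terminal vertex and leaves the later edges unchanged. On each of the corresponding intervals it is therefore affine and increasing.

Glue $J\times\{1\}$ to $J'\times\{0\}$ by $S$ in $(0,1)^2\cup(J\times\{1\})\cup(J'\times\{0\})$. We get an orientable surface $\Sigma$ with a vertical vector field $v$, almost all of whose orbits are complete lines. Put
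\begin{equation}\label{flat}
U=\Sigma\times\R\;,\qquad\Pi_0=v\wedge\partial_\eta\;.
\end{equation}
This is an ergodic amenable Darboux Poisson manifold, with the orbit relation of $S$ as a transversal. In type II the measure $m$ is infinite. So $\cW(U)$ is the given factor.

An orientable surface embeds in $\R^3$ \cite{Richards}. Taking a tubular neighbourhood, we regard $U$ as an open subset of $N$. We make it conull as follows. Suppose given a diffeomorphism $f_k$ of $N$ and a nonempty compact set $K_k\subset U$. Every component of $N\setminus f_k(K_k)$ meets $f_k(U)$, since $N$ is connected. In finitely many of these components, expand a small ball of $f_k(U)$ to a ball that fills almost all the volume of the component, by a compactly supported diffeomorphism. We obtain $f_{k+1}$, equal to $f_k$ on $K_k$, and a compact neighbourhood $K_{k+1}\subset U$ of $K_k$ with ${\rm vol}(N\setminus f_{k+1}(K_{k+1}))<1/k$. We can arrange that the $K_k$ exhaust $U$. Then $\lim f_k$ is an open embedding of $U$ with conull image.

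Finally choose a smooth function $0<u\leq1$ on $U$ that decays so fast that $u\Pi_0$ extends by zero to a smooth tensor $\Pi$ on $N$. It is Poisson, since on $U$ it is tangent to a foliation by surfaces. The leaves in $U$ are unchanged and their area forms have increased. Hence the Darboux property, the type and the flow are preserved. $\square$

\begin{thm}\label{rank_two}
The map $M\mapsto\cW(M)$ is a bijection from the measurable isomorphism classes of ergodic amenable Darboux Poisson manifolds of rank two onto the isomorphism classes of infinite dimensional injective factors. Each class contains a smooth Poisson structure on $\sphere^2$, $\T^3$ or $\sphere^3$. Each such $M$ has a complex polarization that is regular for all $\hbar$.
\end{thm}
{\it Proof}. Injectivity is Proposition \ref{back_forth}. Type I$_\infty$ is realized by the Podle\'s sphere, type II$_1$ by a constant Poisson structure on $\T^3$ whose leaves are dense planes, and the other factors by Proposition \ref{models}. By Proposition \ref{back_forth} again, $M$ is isomorphic to $\R^2$, to the constant structure on $\T^3$, or to a model (\ref{flat}). In each case almost every leaf has Darboux coordinates that are defined up to translation. We transport to $M$ the flat complex structure given by these coordinates. $\square$

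\subsection{A real polarization}

Suppose that the leaves carry a Borel family of singular foliations by circles, whose singular fibres are centres and figure eights. The products $c\times c'$ of two fibres in one leaf define a singular multiplicative polarization. A torus $c\times c'$ has trivial holonomy exactly when both circles enclose an area in $2\pi\hbar\Z$. Let $Y$ be the transversal formed by the circles with this property and, as in \cite{BCST}, by the centres. The {\it groupoid of Bohr--Sommerfeld leaves} is $\cR_Y$.

\begin{prop}\label{real}
Every amenable $M$ of rank two has such a polarization with $W^*(\cR_Y)\simeq\cW(M)$ for all $\hbar$.
\end{prop}
{\it Proof}. We foliate the discs of Lemma \ref{exhaustion} inductively, so that their boundaries are fibres. A disc without children is foliated by concentric circles. In a disc with $r\geq1$ children we extend the foliation by adding $r-1$ figure eights and no centre.

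A disc $P$ then contains $e\leq\area(P)$ centres, and its regular circles form $2e-1$ annuli. The number of Bohr--Sommerfeld circles in an annulus of area $A$ differs from $A/2\pi\hbar$ by at most $1$. So the number $N(P)$ of elements of $Y$ in $P$ satisfies
$$
\frac{\area(P)}{4\pi\hbar}\leq N(P)\leq\Big(\frac1{2\pi\hbar}+3\Big)\area(P)\;.
$$
In particular $Y$ meets each leaf in an infinite set. If $\nu$ exists, integrate these inequalities over $\cP_k$ and let $k\to\infty$. Fatou's lemma shows that $\nu(Y)$ is finite exactly when $m(M)$ is. Now apply (F3) and (F4). $\square$

\medskip

For the Podle\'s sphere with concentric circles, $\cR_Y=\N\times\N$. This is Sheu's groupoid without its unit at infinity, which is a null set.

\section{Stabilization by the Podle\'s sphere}

Lemma \ref{discs} has no analogue in higher dimension. We shall instead compare two leaves $L$ and $L'$ through their product. Each leaf $L'$ is a copy of $\R^{2n'}$, but in general no chart can be chosen as a Borel function of the leaf. The point of the next proposition is that this obstruction disappears if the chart may also depend on a point of $L$, and that such a dependence can be made symplectic.

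Let $\cS$ be the Polish group of symplectomorphisms of $\R^{2n'}$, with the topology of $C^\infty$ convergence on compact sets of maps and inverses. Let $\cA$ be the subgroup generated by the time one maps of compactly supported autonomous hamiltonians.

The subgroup $\cA$ is dense. Indeed, translations, the path $t^{-1}g(t\,\cdot)$ and the connectedness of the linear symplectic group join any $g\in\cS$ to the identity by a hamiltonian isotopy. We can cut off the hamiltonian without changing $g$ on a given ball. We can then approximate it by a hamiltonian that is piecewise constant in time.

\begin{prop}[Absorption]\label{absorption}
Let $M$ and $M'$ be amenable, of ranks $2n$ and $2n'$, with identified leaf spaces. There is a Borel family of symplectomorphisms
$$
\Psi_L:L\times\R^{2n'}\longrightarrow L\times L'\;.
$$
Consequently $M\times\R^{2n'}\cong M'\times\R^{2n}$.
\end{prop}
{\it Proof}. We first find charts $\psi_x:\R^{2n'}\to L'_x$, $x\in X_0$, such that
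\begin{equation}\label{reduction}
\psi_x^{-1}\psi_y\in\cA\qquad\mbox{for all }(x,y)\in\cR\;.
\end{equation}
This is the familiar reduction of a cocycle of a hyperfinite relation to a dense subgroup, cf.\ \cite{GS}. Start from arbitrary charts $\varphi'_x$, let $\cR_0$ be equality, and fix a complete metric on $\cS$. Suppose that (\ref{reduction}) holds on $\cR_k$. In each class of $\cR_{k+1}$ choose a point $x_0$, and choose a point $x_c$ in each of its $\cR_k$-classes $c$ that does not contain $x_0$. By density there are symplectomorphisms $\gamma_c$ of $L'$, arbitrarily close to the identity, with $\psi_{x_0}^{-1}\gamma_c\psi_{x_c}\in\cA$. Replace $\psi_x$ by $\gamma_c\psi_x$ for $x\in c$.

The transition maps on $\cR_k$ do not change, and (\ref{reduction}) now holds on $\cR_{k+1}$. Since $c$ is finite, we can require that each ${\varphi'_x}^{-1}\psi_x$ moves by less than $2^{-k}$. The charts then converge and each transition map is eventually constant. This proves (\ref{reduction}).

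Next let $K\subset L$ be compact, let $O$ be an open neighbourhood of $K$, and let $a\in\cA$. We claim that there is a symplectomorphism $\tilde a$ of $L\times\R^{2n'}$, compactly supported in $O\times\R^{2n'}$, with
\begin{equation}\label{cutoff}
\tilde a=\id\times a\qquad\mbox{on }K\times\R^{2n'}\;.
\end{equation}
It suffices to treat the time one map of a hamiltonian $H$. Take $\rho\in C^\infty_c(O)$ equal to $1$ near $K$. Over $K$ the vector field of $\rho(y)H(z)$ is $(0,\chi_H)$, so its time one map has the required properties. Note that $O$ may be arbitrarily thin.

Now take the packings of $M$ given by Lemma \ref{exhaustion}. Each member $P$ lies over a point of $X_0$ and so has a chart $\psi_P$. We define by induction symplectomorphisms $G_P$ of $L\times\R^{2n'}$, compactly supported in ${\rm int}\,P\times\R^{2n'}$. Let $P_1,\ldots,P_r$ be the children of $P$, with disjoint open neighbourhoods $O_i\subset{\rm int}\,P$. Apply (\ref{cutoff}) to $P_i$, $O_i$ and $a_i=\psi_P^{-1}\psi_{P_i}$, and put
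$$
G_P=\prod_{i=1}^r\tilde a_i\,G_{P_i}\;,\qquad\Psi_P=(\id\times\psi_P)\,G_P\;.
$$
The factors of the product have disjoint supports, and $G_P=\id$ if $r=0$.

The map $G_P$ preserves $P\times\R^{2n'}$, so $\Psi_P$ sends this set onto $P\times L'$. On $P_i\times\R^{2n'}$ we have
$$
\Psi_P=(\id\times\psi_Pa_i)\,G_{P_i}=\Psi_{P_i}\;.
$$
Hence the restrictions of the $\Psi_P$ to the sets $P\times\R^{2n'}$ are compatible. Every compact subset of $L$ lies in the interior of some $P$, so they glue to a symplectomorphism $\Psi_L$ onto $L\times L'$.

Exchanging $M$ and $M'$, we also get a Borel family $L'\times\R^{2n}\to L'\times L$. Composing the first family with the exchange of factors and with the inverse of the second gives the last assertion. $\square$

\begin{thm}\label{main}
Let $M$ and $M'$ be ergodic amenable Darboux Poisson manifolds of rank $2n$. The following are equivalent:
\begin{itemize}
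\item[$i$)] $M\times\sphere^2\cong M'\times\sphere^2$;
\item[$ii$)] $\cW(M)\,\bar\otimes\,B(\ell^2)\simeq\cW(M')\,\bar\otimes\,B(\ell^2)$;
\item[$iii$)] the modular flows are conjugate, and either both manifolds have a conull leaf or neither has.
\end{itemize}
The product $M\times\sphere^2$ has a regular complex polarization, and its quantization is $\cW(M)\,\bar\otimes\,B(\ell^2)$. For each $n$, every properly infinite injective factor arises in this way from a compact $M$.
\end{thm}
{\it Proof}. Conditions ($ii$) and ($iii$) are equivalent by (F4). The manifolds $M$ and $M\times\sphere^2$ have the same leaf space, so ($i$) implies ($iii$) by Lemma \ref{flow}.

Assume ($iii$). Theorem \ref{rank_two} gives $Z$ of rank two with $\cW(Z)\simeq\cW(M)$. By (F2), or trivially in type I$_\infty$, the leaf space of $Z$ can be identified with that of $M$ and with that of $M'$. Proposition \ref{absorption} gives
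\begin{equation}\label{normal_form}
M\times\R^2\;\cong\;Z\times\R^{2n}\;\cong\;M'\times\R^2\;,
\end{equation}
which is ($i$).

The flat polarizations of $Z$ and $\R^{2n}$ define, through (\ref{normal_form}), a regular polarization of $M\times\sphere^2$. This product is never of type II$_1$, so Theorem \ref{quantization} identifies its quantization as stated. For the last assertion take $M=Z\times(\sphere^2)^{n-1}$, with $Z$ one of the compact models of Theorem \ref{rank_two}. $\square$

\begin{rem}{\rm
By (\ref{normal_form}), the polarization of Proposition \ref{real} and the harmonic oscillator polarization of $\R^{2n}$ define a singular real polarization of $M\times\sphere^2$. Its groupoid of Bohr--Sommerfeld leaves is $\cR_{Y\times\N^n}$, whose algebra is again $\cW(M)\,\bar\otimes\,B(\ell^2)$.}
\end{rem}

\begin{rem}{\rm
Neither the Darboux condition nor amenability can be dropped. If $D$ is an open disc of finite area, the leaves of $Z\times D\times\sphere^2$ determine the area of $D$ by Gromov's nonsqueezing theorem, while the modular flow is that of $Z$. If a cocompact surface group is embedded densely in $SO(3)$, the suspension of its translation action is a Darboux Poisson manifold of rank two and type II$_1$. It is not amenable, so it is not stably isomorphic to the constant structure on $\T^3$.}
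\end{rem}

\section{Symplectic rigidity in rank four}

We now show that the factor $\sphere^2$ cannot be removed from Theorem \ref{main}, even if the types are assumed to agree. Let $B(a)\subset\C^2$ be the closed ball $\pi|z|^2\leq a$, of volume $a^2/2$. For $M$ of rank four and type II$_1$ define the {\it packing density}
$$
d_M(a)=\sup_{\cP}\;m\Big(\bigcup\cP\Big)\Big/m(M)\;,
$$
where $\cP$ runs over the packings by symplectic images of $B(a)$. This function is an invariant of measurable isomorphism.

For $\beta>0$ put $G(\mu)=\beta(1+\mu)^{-1-\beta}$. Write $z=\sqrt{\mu/\pi}\,e^{2\pi i\vartheta}$, so that the standard form of $\C$ is $d\mu\wedge d\vartheta$. Let $v$ be a constant vector field of irrational slope on $\T^2$, and let $\xi$ be the time along its orbits. We define
$$
M_\beta=\T^2\times\{(\eta,z)\in\R\times\C\,:\,0<\eta<G(\mu)\}\;,
$$
with the constant Poisson structure whose leaves lie over the orbits of $v$ and carry the form $d\eta\wedge d\xi+d\mu\wedge d\vartheta$.

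\begin{lemma}
$M_\beta$ is an ergodic amenable Darboux Poisson manifold of rank four and type {\rm II}$_1$.
\end{lemma}
{\it Proof}. The leaf space is that of an irrational rotation. The measure $m$ is the Lebesgue measure, of total mass $\int_0^\infty G=1$. Let $\psi(\eta,\mu)=\log(\eta/(G(\mu)-\eta))$ and define on a leaf
$$
\eta'=\psi(\eta,\mu)\;,\qquad\xi'=\xi/\partial_\eta\psi\;,\qquad z'=e^{-2\pi i\,\xi'\partial_\mu\psi}\,z\;.
$$
This is a diffeomorphism onto $\R^2\times\C$. It is symplectic, because $\mu'=\mu$ and $\xi'd\eta'+\vartheta'd\mu=\xi\,d\eta+\vartheta\,d\mu$ locally on $z\neq0$. $\square$

\medskip

We recall the obstruction that we need from \cite[Theorem 1.4 and Section 1.3]{ECH}. Let $\Omega$ be a compact region of the first quadrant, bounded by the axes and by the graph of a convex piecewise linear function with rational slopes that decreases to zero. Let $X_\Omega=\{\pi(|z_1|^2,|z_2|^2)\in\Omega\}\subset\C^2$. The weight expansion decomposes $\Omega$ into finitely many triangles $\Delta_i$, where $\Delta_i$ is equivalent under $SL_2(\Z)$ and translations to the triangle with vertices $(0,0)$, $(w_i,0)$, $(0,w_i)$. The $k$-th ECH capacity of $X_\Omega$ is that of $\coprod B(w_i)$. By monotonicity, if $k$ disjoint copies of $B(a)$ embed symplectically in $X_\Omega$, there are integers $n_i\geq0$ with
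\begin{equation}\label{ech}
ka\leq\sum_in_iw_i\;,\qquad\sum_i\frac{n_i^2+n_i}2\leq k\;.
\end{equation}

\begin{thm}\label{rigidity}
For all $a>0$,
$$
\frac{\beta a}{8(1+a)^{1+\beta}}\;\leq\;d_{M_\beta}(a)\;\leq\;\frac{32}{(1+a/4)^{\beta}}\;.
$$
Hence the $M_\beta$ are pairwise non isomorphic, although they have the same type and the same modular flow, and all the $M_\beta\times\sphere^2$ are isomorphic.
\end{thm}
{\it Proof}. For the lower bound put $\ell=2a/G(a)$ and cut the orbits of $v$, in a Borel way, into open intervals $I$ with lengths between $\ell$ and $2\ell$. The rectangle $I\times(0,G(a))$ contains a closed disc of area $a$. Its product with $\{\mu\leq a\}$ lies in $M_\beta$ and contains a copy of $B(a)$. These balls have total measure at least $(a^2/2)/2\ell=aG(a)/8$.

For the upper bound consider any packing by copies of $B(a)$. Keep the balls on which $\xi$ varies by at most $r$, and let $d_r$ be the measure of their union. It suffices to bound $d_r$ uniformly in $r$. Fix $T>0$. Averaging over $\T^2$, we find a leaf in which these balls fill a volume at least $Td_r$ of the region $0\leq\xi\leq T$. The balls that meet this region lie in $-r\leq\xi\leq T+r$, so their number $k$ is finite, and
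\begin{equation}\label{count}
Td_r\leq ka^2/2\;.
\end{equation}
Let $S=T+2r+1$. The map
$$
(\xi,\eta,z)\mapsto\big(z,\sqrt{S\eta/\pi}\,e^{2\pi i\xi/S}\big)
$$
embeds the larger region symplectically in $\{\mu_2<S\,G(\mu_1)\}\subset\C^2$, where $\mu_j=\pi|z_j|^2$. The function $SG$ is strictly convex and the union of the $k$ balls is compact. Using finitely many tangent lines of rational slope, we find $\Omega$ below the graph of $SG$ such that the interior of $X_\Omega$ contains the balls. So (\ref{ech}) holds.

The projection of $\Delta_i$ on the $\mu_1$-axis has length at least $w_i$, since two of its edges are $w_i$ times a basis of $\Z^2$. Shrink $\Delta_i$ by a factor $1/2$ towards a rightmost vertex. The resulting triangle has area $w_i^2/8$ and lies in $\mu_1\geq w_i/2$. Therefore
$$
\sum_{w_i>a/2}w_i^2\;\leq\;8S\int_{a/4}^\infty G\;=\;8S(1+a/4)^{-\beta}\;.
$$
By (\ref{ech}) we have $\sum n_i\leq k$ and $\sum n_i^2\leq2k$. Separating the weights $w_i\leq a/2$ and applying the Cauchy--Schwarz inequality to the others, we get
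$$
ka\leq\frac{ka}2+\Big(16\,kS\,(1+a/4)^{-\beta}\Big)^{1/2}\;.
$$
Thus $ka^2/2\leq32S(1+a/4)^{-\beta}$. We combine this with (\ref{count}) and let $T\to\infty$ to obtain the upper bound.

The two bounds give $\beta=-\lim_{a\to\infty}\log d_{M_\beta}(a)/\log a$, so $\beta$ is an invariant. The last assertion follows from Theorem \ref{main}. $\square$

\section{Conclusions}

\noindent{\bf What quantization remembers}. For the Poisson manifolds considered here, the analogy between the modular class and the modular automorphism group becomes an equivalence of classification problems, in which the Podle\'s sphere plays the part of $B(\ell^2)$. In rank two the von Neumann algebra loses no measurable information. In higher rank whatever is lost disappears after one stabilization, and the packing density is an example of it.

\smallskip
\noindent{\bf The prequantization cocycle}. The second class emphasized in \cite{BCST}, that of the Poisson tensor, does not appear among our invariants. The reason is seen in the proof of Theorem \ref{quantization}: amenability makes the prequantization cocycle measurably trivial. We expect this class to be needed without amenability. It is also needed for $C^*$-algebras, about which we claim nothing: the irrational rotation algebras depend on it, while their traces all give the same factor.

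\smallskip
\noindent{\bf Open cases}. We do not know whether the stabilization is necessary in type III, or whether an analogue of Theorem \ref{rigidity} holds in rank at least six, where the obstruction (\ref{ech}) is not available. We also do not know whether the manifolds $M_\beta$ themselves carry regular complex polarizations.

\begin{thebibliography}{99}

\bibitem{BH} M. Berm\'udez, G. Hector, {\it Laminations hyperfinies et rev\^etements}, Ergodic Theory Dynam. Systems {\bf 26} (2006).

\bibitem{BCQT} F. Bonechi, N. Ciccoli, J. Qiu, M. Tarlini, {\it Quantization of Poisson manifolds from the integrability of the modular function}, Comm. Math. Phys. {\bf 331} (2014).

\bibitem{BCST} F. Bonechi, N. Ciccoli, N. Staffolani, M. Tarlini, {\it The quantization of the symplectic groupoid of the standard Podle\'s sphere}, J. Geom. Phys. {\bf 62} (2012).

\bibitem{BGR} L. G. Brown, P. Green, M. A. Rieffel, {\it Stable isomorphism and strong Morita equivalence of $C^*$-algebras}, Pacific J. Math. {\bf 71} (1977).

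\bibitem{ECH} K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings, V. G. B. Ramos, {\it Symplectic embeddings into four-dimensional concave toric domains}, J. Topol. {\bf 7} (2014), arXiv:1310.6647.

\bibitem{Connes76} A. Connes, {\it Classification of injective factors}, Ann. of Math. {\bf 104} (1976).

\bibitem{Connes79} A. Connes, {\it Sur la th\'eorie non commutative de l'int\'egration}, in Lecture Notes in Math. {\bf 725}, Springer, 1979.

\bibitem{CFW} A. Connes, J. Feldman, B. Weiss, {\it An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems {\bf 1} (1981).

\bibitem{CT} A. Connes, M. Takesaki, {\it The flow of weights on factors of type III}, T\^ohoku Math. J. {\bf 29} (1977).

\bibitem{CF} M. Crainic, R. L. Fernandes, {\it Integrability of Poisson brackets}, J. Differential Geom. {\bf 66} (2004).

\bibitem{DH} A. H. Dooley, T. Hamachi, {\it Nonsingular dynamical systems, Bratteli diagrams and Markov odometers}, Israel J. Math. {\bf 138} (2003).

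\bibitem{Dye} H. A. Dye, {\it On groups of measure preserving transformations I}, Amer. J. Math. {\bf 81} (1959).

\bibitem{EG} Y. Eliashberg, M. Gromov, {\it Convex symplectic manifolds}, in Proc. Sympos. Pure Math. {\bf 52}, Part 2, Amer. Math. Soc., 1991.

\bibitem{Feldman} J. Feldman, {\it Changing orbit equivalences of $\R^d$ actions, $d\geq2$, to be $C^\infty$ on orbits}, Internat. J. Math. {\bf 2} (1991); correction, {\bf 3} (1992).

\bibitem{FM} J. Feldman, C. C. Moore, {\it Ergodic equivalence relations, cohomology, and von Neumann algebras I, II}, Trans. Amer. Math. Soc. {\bf 234} (1977).

\bibitem{GS} V. Ya. Golodets, S. D. Sinel'shchikov, {\it Classification and structure of cocycles of amenable ergodic equivalence relations}, J. Funct. Anal. {\bf 121} (1994).

\bibitem{GreeneShiohama} R. E. Greene, K. Shiohama, {\it Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. {\bf 255} (1979).

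\bibitem{Haagerup} U. Haagerup, {\it Connes' bicentralizer problem and uniqueness of the injective factor of type III$_1$}, Acta Math. {\bf 158} (1987).

\bibitem{Hawkins} E. Hawkins, {\it A groupoid approach to quantization}, J. Symplectic Geom. {\bf 6} (2008).

\bibitem{JHawkins} J. Hawkins, {\it Diffeomorphisms of manifolds with nonsingular Poincar\'e flows}, J. Math. Anal. Appl. {\bf 145} (1990).

\bibitem{Katznelson} Y. Katznelson, {\it The action of diffeomorphism of the circle on the Lebesgue measure}, J. Analyse Math. {\bf 36} (1979).

\bibitem{Kechris} A. S. Kechris, {\it Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Krieger} W. Krieger, {\it On ergodic flows and the isomorphism of factors}, Math. Ann. {\bf 223} (1976).

\bibitem{McDuff} D. McDuff, {\it The symplectic structure of K\"ahler manifolds of nonpositive curvature}, J. Differential Geom. {\bf 28} (1988).

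\bibitem{Richards} I. Richards, {\it On the classification of noncompact surfaces}, Trans. Amer. Math. Soc. {\bf 106} (1963).

\bibitem{Rudolph} D. Rudolph, {\it Smooth orbit equivalence of ergodic $\R^d$ actions, $d\geq2$}, Trans. Amer. Math. Soc. {\bf 253} (1979).

\bibitem{Sheu} A. J.-L. Sheu, {\it Quantum spheres as groupoid $C^*$-algebras}, Quart. J. Math. Oxford {\bf 48} (1997).

\bibitem{Slutsky} K. Slutsky, {\it Smooth orbit equivalence of multidimensional Borel flows}, arXiv:2101.08411.

\bibitem{Weinstein} A. Weinstein, {\it The modular automorphism group of a Poisson manifold}, J. Geom. Phys. {\bf 23} (1997).

\bibitem{WeXu} A. Weinstein, P. Xu, {\it Extensions of symplectic groupoids and quantization}, J. Reine Angew. Math. {\bf 417} (1991).

\end{thebibliography}

\end{document}
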